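\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Rab}{\mathcal R_{\mathrm{ab}}}
\newcommand{\hZ}{\widehat Z}
\newcommand{\hn}{\widehat\nu}
\newcommand{\ho}{\widehat\omega}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Compactness for large mass monopoles]{Compactness for large mass $\mathrm G_2$ and Calabi--Yau monopoles: uniform energy bounds and instanton bubbling}
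\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large mass $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ monopoles on an asymptotically conical $\mathrm G_2$-manifold or Calabi--Yau $3$-fold concentrate along a calibrated cycle of codimension three. We prove that their unrenormalized energy is locally bounded away from this cycle, uniformly in the mass. Nothing is assumed about the singularities or multiplicities of the cycle. It follows that a subsequence converges smoothly to an abelian monopole outside a compact set. This set is the union of the cycle and the support of an associative, respectively holomorphic, current of finite mass which records instanton bubbling. It also follows that Li's $L^2$-harmonic corrections are bounded and that no curvature concentration escapes to infinity. The proof rests on a coercivity estimate for the Yang--Mills--Higgs imbalance, obtained from an interaction inequality for pairs of coassociative planes.
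\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Let $(X^n,g,\Theta)$ be an asymptotically conical (AC) $\mathrm G_2$-manifold, with $n=7$ and $\Theta=\psi$, or an AC Calabi--Yau $3$-fold, with $n=6$ and $\Theta=\operatorname{Re}\Omega$. A monopole is a pair $(\nabla,\Phi)$ of a connection and an adjoint Higgs field satisfying
\[
F_\nabla\wedge\Theta=*\nabla\Phi,
\]
together with $F_\nabla\wedge\omega^2=0$ when $n=6$. Its mass $m$ is the limit of $|\Phi|$ at infinity. Donaldson and Segal \cite{DS} proposed that monopoles of large mass concentrate along coassociative or special Lagrangian cycles and become abelian elsewhere, so that counting monopoles amounts to counting these cycles.

Such a count needs a compactness theorem. The theory of Uhlenbeck and Tian \cite{Tian} provides one when the energy is locally bounded, but the energy of a monopole is of order $m$. Away from the limiting cycle, the general bound available so far is $o(m)$. An instanton bubble costs only $O(1)$, so this leaves room for unboundedly many bubbles, possibly dense in $X$. In particular, it was not known whether a large mass sequence must subconverge on any open set. This paper replaces $o(m)$ by $O(1)$ and deduces the compactness theorem.

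\subsection{Relation to previous work and contributions}

Fadel, Nagy and Oliveira \cite{FNO} described the asymptotics of a single monopole. Li \cite{Li1} extracted from a large mass sequence a calibrated integral cycle $T$ and a singular abelian monopole. The latter is an $L^1_{\mathrm{loc}}$ limit, taken after adding $L^2$-harmonic $2$-forms $\sigma_i$ to the longitudinal curvatures. Parise, Pigati and Stern \cite{PPS} proved a variational compactness theorem for the charge currents.

Fadel and Oliveira \cite{FO} identified the limits of \cite{Li1} and \cite{PPS}. They compared $\cS=\spt T$ with the limiting Higgs zero set $\mathcal Z$, the limiting nonabelian locus $\cC$, and the set $\mathcal O$ where effective codimension-three monotonicity fails. They proved $\cS\subset\mathcal Z\subset\cC=\cS\cup\mathcal O$ and $\|\sigma_i\|_{L^2}=o(m_i^{1/2})$, and established abelianization on $\Rab=X\setminus\cC$. In \cite[Section 8]{FO} they ask how large $\cC$ can be, whether $\Rab$ is nonempty, whether concentration can escape to infinity, and whether the $\sigma_i$ are bounded.

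The closest result is due to Li \cite{Li2}, who assumes that $T$ is a multiple of a smooth embedded submanifold. He bounds the energy away from $T$ by $O(1+D^2/m)$, where $D/m$ measures the $L^2$ distance from the monopole cores to a nearby calibrated submanifold. This gives compactness away from $T$ when $D^2=O(m)$. The main purpose of that paper is to extract Fueter sections, which we do not attempt.

We answer the four questions above with no hypothesis on $T$ or on the position of the cores. The new ingredients are:
\begin{enumerate}
\item[(i)] an explicit exact form with a positivity property on all pairs of coassociative planes, which controls the tilt of the charge current without a reference submanifold;
\item[(ii)] a packing estimate for balls of high density, which substitutes for monotonicity;
\item[(iii)] a coercivity estimate, with $O(1)$ error, for the imbalance $|F_\nabla|^2-|\nabla\Phi|^2$.
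\end{enumerate}

Several tools come from earlier work. The charge form built from a convex regularization of $|\Phi|$, and the comparison of its flux with Chern numbers, appear in \cite{Li2}. The BV estimate for slices of a closed current goes back to \cite{AK,JS}. The use of two variables in (i) is in the spirit of interaction Morawetz estimates \cite{CKSTT}, and the normal vector fields in it are weighted versions of those in Allard's tilt estimate \cite{Allard}.

\subsection{Main results}

We work in the \emph{Main Setting} of \cite{FO}. Thus $X$ has one end, with link $\Sigma$ and radius function $\rho$, and $(\nabla_i,\Phi_i)$ are monopoles on a fixed $\mathrm{SU}(2)$- or $\mathrm{SO}(3)$-bundle, with curvatures $F_i$. They satisfy $0<\|\nabla_i\Phi_i\|_{L^2}<\infty$ and $|F_i|\leqslant C_i\rho^{-2}$, have the same monopole class $\beta\in H^2(\Sigma;\mathbb R)$, and have masses $m_i\to\infty$. The inner product on the Lie algebra $\mathfrak{su}(2)$ is $-2\tr(ab)$. Put $e_i=|F_i|^2+|\nabla_i\Phi_i|^2$. By \cite[Theorem 1]{FO} we may pass to a subsequence with $m_i^{-1}e_i\vol\rightharpoonup8\pi\|T\|$, and $\cS=\spt T$ is compact. The set $\cC$ is the Kuratowski upper limit of Li's loci
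\[
C_{\Lambda_0,i}=\Bigl\{x: m_i^{-2}\int_X\max\{d(x,\cdot),m_i^{-1}\}^{2-n}|F_i|^2>\Lambda_0^{-1}\Bigr\},
\]
where $\Lambda_0$ is a fixed large constant. These loci contain the zeros of $\Phi_i$ for large $i$.

\begin{introtheorem}[Uniform energy bounds]\label{thm:A}
In the Main Setting the following hold.
\begin{enumerate}
\item[(i)] For every compact $K\subset X\setminus\cS$, one has $\sup_i\int_Ke_i<\infty$.
\item[(ii)] For every compact $K\subset X$, one has $\sup_i\int_K(|F_i|-|\nabla_i\Phi_i|)^2<\infty$.
\item[(iii)] There are $R_1$ and $C$ such that $|F_i|\leqslant C\rho^{-2}$ on $\{\rho\geqslant R_1\}$ for all large $i$.
\end{enumerate}
\end{introtheorem}

\begin{introtheorem}[Compactness]\label{thm:B}
In the Main Setting, the corrections $\sigma_i$ are bounded in $L^2(X)$, and the loci $C_{\Lambda_0,i}$ eventually lie in a fixed compact set. After passing to a subsequence, there are a closed $2$-form $\omega_\infty$ and a function $v_T$, smooth on $X\setminus\cS$ and satisfying $\omega_\infty\wedge\Theta=-*dv_T$, and an integer rectifiable $(n-4)$-current $W$ in $X\setminus\cS$, with the following properties.
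\begin{enumerate}
\item[(i)] $W$ has finite mass, bounded support, and no boundary in $X\setminus\cS$. It is associative if $n=7$ and holomorphic if $n=6$.
\item[(ii)] On $X\setminus\cS$ one has $e_i\vol\rightharpoonup(|\omega_\infty|^2+|dv_T|^2)\vol+16\pi^2\|W\|$.
\item[(iii)] For this subsequence, $\cC=\cS\cup\spt W$. In particular, $\cC$ is compact, $\mathcal H^{n-4}(\mathcal O\setminus\cS)<\infty$, and $\Rab$ is open, dense and of full measure.
\item[(iv)] On $\Rab$, the pairs $(\nabla_i,\Phi_i-m_i\Phi_i/|\Phi_i|)$ converge in $C^\infty_{\mathrm{loc}}$, modulo gauge, to an abelian monopole with curvature $\omega_\infty$ and Higgs field $-v_T$.
\end{enumerate}
\end{introtheorem}

\begin{introcorollary}[Instanton bubbling is the only obstruction]\label{cor:C}
Along this subsequence, $\mathcal O\subset\cS$ if and only if $W=0$. In that case the convergence is smooth on all of $X\setminus\cS$, and $\Phi_i^{-1}(0)\to\cS$ in the Hausdorff distance of $X$.
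\end{introcorollary}

The proof starts from the fact that the imbalance is a Chern--Weil density, so its integral is essentially bounded above by topology. Instantons contribute positively to this integral. The difficulty is that two sheets of monopole cores with different tangent planes contribute negatively, as do bound clusters of monopoles. A priori these terms could pay for unboundedly many instantons. We bound the first kind by the interaction inequality. We remove the second kind by an integral identity, applied at a scale where the clusters are isolated.

\subsection{Organization}

Section~\ref{sec:2} collects notation and local estimates. Section~\ref{sec:3} introduces a defect measure and shows that it controls the regions of low and of high density. Section~\ref{sec:4} proves the interaction inequality and the decay of the tilt. Section~\ref{sec:5} proves coercivity. The main results follow in Section~\ref{sec:6}, and Section~\ref{sec:7} states what remains open.

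\section{Analytic foundations}\label{sec:2}

\subsection{Notation and conventions}

If $n=7$, put $M=X$. If $n=6$, put $M=X\times S^1$ and $\psi=\operatorname{Re}\Omega\wedge d\theta+\frac12\omega^2$. Calabi--Yau monopoles then pull back to $\mathrm G_2$-monopoles on $M$, and we also pull back $\cS$ and $\rho$. In both cases $\varphi=*\psi$. After a constant rescaling, all balls of radius $10^4$ in $M$ are uniformly close to Euclidean balls.

We suppress the index $i$ and assume it is large. Constants $C,c>0$ are independent of $i$, and $o(1)$ refers to $i\to\infty$. The Laplacian $\Delta$ is nonnegative. Functions are identified with measures using $\vol$, and $kB$ denotes the concentric dilate of a ball $B$. A tensor at $x$ is extended by parallel transport along geodesics from $x$. Inside a ball of radius $s$, different chains of such transports differ by a \emph{holonomy error} $O(s^2)$.

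Write $\e=1/m$, $a=\nabla\Phi$, $h=|\Phi|/m$, $\Psi=\Phi/|\Phi|$, and use $\parallel,\perp$ for components relative to $\Psi$. Put
\[
\mu=\e(|F|^2+|a|^2),\qquad \nu=2\e|a|^2,\qquad Z=2\e\ip{a\wedge F}.
\]
Then $dZ=0$, $|Z|\leqslant\mu$ and $\ip{Z,\varphi}=\nu$. We use the following known facts.
\begin{enumerate}
\item[(F1)] The pair solves $\nabla^*\nabla\Phi=0$ and $d_\nabla^*F=[a,\Phi]$. One has $h\leqslant1$, and $m(1-h^2)$ is the Green potential of $\nu$ \cite[Theorem 2.5]{FO}.
\item[(F2)] The number $\nu(M)$ is independent of $i$. Both $\mu$ and $\nu$ converge to a measure on $\cS$ with this total mass \cite[Theorem 1]{FO}.
\item[(F3)] For a fixed constant $\widetilde C$, the function $y(s)=\int_{\{\rho\leqslant s\}\subset X}|F|^2-\int_X|a|^2-\widetilde C$ satisfies $y(s)\leqslant Cs^{n-4}$ for $s\geqslant R_0$. If $y(s)>0$, then $s^{4-n}y(s)\leqslant e^{Cs^{\nu_0}}s'^{\,4-n}y(s')$ for $s'\geqslant s$, where $\nu_0<0$ is the AC rate. Moreover $\mu(B_1(x))\leqslant C(\rho(x)^{4-n}+\e)$. See \cite[Lemma 2.3]{Li1} and \cite[Lemma 2.20, its proof, and Corollary 2.21]{FO}.
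\item[(F4)] One has $\frac{d}{ds}\bigl(e^{cs^2}s^{-4}\mu(B_s)\bigr)\geqslant-e^{cs^2}s^{-5}(\mu-\nu)(B_s)$. If $s^{-3}\int_{B_s}(|F|^2+|a|^2)$ is small, then it bounds $s^{4+2l}|\nabla^l(F,a)|^2$ on $B_{s/2}$, up to a constant $C_l$ \cite[Theorems B.1 and C.4]{FO}.
\end{enumerate}

Fix $R\geqslant R_0$ such that $\{\rho\geqslant R\}$ is at distance more than $20$ from $\cS$. Let $w$ be a smooth nonincreasing function of $\rho$, equal to $1$ for $\rho\leqslant R$ and to $e^{-\rho}$ for large $\rho$. Then $\int w\mu\leqslant C$. For a ball $B$, we write $w(B)$ for the value of $w$ at its centre.

A \emph{plane} will mean a unit simple $3$-form $\pi$ with $\ip{\pi,\varphi}=1$. Its kernel is coassociative. We call the directions in the kernel tangential and the orthogonal ones normal. Every term of $\varphi-\pi$ has exactly two tangential indices \cite{HL}. For a $3$-form $\xi$ with $|\xi|\leqslant1$, define the \emph{excess density}
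\begin{equation}\label{eq:E}
E_\xi=\mu-\ip{Z,\xi}=\e\bigl(|F-\iota_a\xi|^2+|a\wedge\xi|^2+(1-|\xi|^2)|a|^2\bigr).
\end{equation}
For a plane, $E_\pi$ measures the failure of the Bogomolny equation in the normal directions together with all remaining components of $(F,a)$. From \eqref{eq:E}, $E_\pi\geqslant\e(|F|-|a|)^2$ and $E_\pi+E_{\pi'}\geqslant\mu(2-|\pi+\pi'|)$ we obtain
\begin{equation}\label{eq:Eprops}
\begin{gathered}
\mu\leqslant C(\nu+E_\pi),\qquad |\mu-\nu|^2\leqslant C\mu E_\pi,\\
|\pi-\pi'|^2\mu\leqslant4(E_\pi+E_{\pi'}),\qquad E_{\pi'}\leqslant2E_\pi+C|\pi-\pi'|^2\mu.
\end{gathered}
\end{equation}

Fix a smooth nondecreasing $f$ on $[0,1]$ with $f(h)=2h$ near $0$, $f(h)\geqslant h$, and $f=1$ on $[\frac34,1]$. As in \cite{Li2}, put
\begin{gather*}
\widehat a=f'(h)a^\parallel+\frac{f(h)}ha^\perp,\qquad \ho=\ip{f(h)\Psi,F},\qquad \hZ=2d\ho=2\e\ip{\widehat a\wedge F},\\
\hn=\ip{\hZ,\varphi}=2\e\ip{\widehat a,a},\qquad V=2m\int_h^1f.
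\end{gather*}
Differentiating $V$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hat}
\begin{gathered}
\Delta V=\hn\geqslant0,\qquad c\nu\leqslant\hn+\e|dV|^2\leqslant C\nu,\\
|\hZ|^2\leqslant C\hn\mu,\qquad |\hZ-\hn\pi|^2\leqslant C\hn E_\pi.
\end{gathered}
\end{equation}
For the last inequality, apply $a\wedge F-|a|^2\pi=a\wedge(F-\iota_a\pi)-\iota_a(a\wedge\pi)$ to each Lie algebra component. Since $m(1-h)\leqslant V\leqslant2m(1-h)$, (F1) gives
\begin{equation}\label{eq:Green}
V(x)\leqslant C+C\int_{B_1(x)}d(x,\cdot)^{-5}\nu.
\end{equation}
On $\{h>\frac34\}$, the curvature of the circle reduction defined by $\Psi$ is a closed form
\begin{equation}\label{eq:Chern}
\ho-\varkappa\ \text{ with periods in }2\pi\mathbb Z,\qquad|\varkappa|\leqslant C|\nabla\Psi|^2\leqslant C\e\nu.
\end{equation}

\subsection{Regular balls}

A ball $B_s(x)$ with $s\geqslant\e$ is \emph{$\Lambda$-regular} if $\mu(B_{s'}(x))\leqslant\Lambda s'^4$ for all $s\leqslant s'\leqslant10^3$. Constants in statements about such balls may depend on $\Lambda$.

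\begin{lemma}[Potential estimates]\label{lem:pot}
If $B$ is $\Lambda$-regular of radius $s$, and $\tau\leqslant\frac12$, then
\begin{enumerate}
\item[(a)] $\e s^{-2}\int_BV^2\leqslant C(\e/s)^{1/3}s^4$;
\item[(b)] $\int_B(\nu+\e s^{-2}V^2)\leqslant C\hn(2B)+C\e s^3$;
\item[(c)] $\nu(\tau B)\leqslant C\hn(B)+C\tau^7\nu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Green} and Minkowski's inequality, $\int_{2B}V^{4/3}\leqslant Cs^{7-4/3}$. With $V\leqslant2m$ this gives (a).

On $2B$ write $V=V_1+V_2$, where $V_1$ is harmonic and $V_2$ has zero boundary values. Both lie between $0$ and $V$. Then $\e\int|dV_2|^2=\e\int V_2\hn\leqslant2\hn(2B)$, while $V_1+s|dV_1|\leqslant C/s$ on $B$. Now (b) follows from \eqref{eq:hat} and the Poincar\'e inequality. For (c), decompose $V$ on $B$ instead, and use $\int_{\tau B}|dV_1|^2\leqslant C\tau^7\int_B|dV|^2$.
\end{proof}

For a small fixed $\epsilon_0$, define a local version of Li's locus,
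\[
\cN=\Bigl\{x:\e\int_{B_1(x)}\max\{d(x,\cdot),\e\}^{-5}\mu\geqslant\epsilon_0\Bigr\},
\]
and let $\cN^+$ be its neighbourhood of radius $\e\log^2m$.

\begin{lemma}[The nonabelian set]\label{lem:N}
\textup{(a)} Outside $\cN$ one has $h>\frac34$ and
\[
|F^\perp|+|a^\perp|\leqslant Cm^2e^{-cm\min\{1,d(\cdot,\cN)\}}.
\]
\textup{(b)} If $B$ is $\Lambda$-regular of radius $s\leqslant1$ and $s/\e$ is large, then $\cN\cap\frac34B$ is covered by balls of radii $s_j$ with $\sum s_j^4\leqslant C\mu(B)$.
\end{lemma}

\begin{proof}
Part (a) is the standard argument of \cite{JT} and \cite[Proposition 2.18]{Li1}. Put $\mathcal F=(F,a)$. Outside $\cN$, (F4) and \eqref{eq:Green} show that $\e^2|\mathcal F|+\e^3|\nabla\mathcal F|+(1-h)$ is small. The Weitzenb\"ock formula has the form
\begin{equation}\label{eq:Weitz}
\nabla^*\nabla\mathcal F=-|\Phi|^2\mathcal F^\perp+[\mathcal F,\mathcal F]+\mathrm{Rm}*\mathcal F.
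\end{equation}
Since $|\nabla\Psi|\leqslant C\e|a^\perp|$ and $(\nabla^*\nabla\Psi)^\perp=2\nabla\log h\cdot\nabla\Psi$, it gives $\Delta|\mathcal F^\perp|\leqslant-\frac14m^2|\mathcal F^\perp|$. The maximum principle yields the decay.

For (b), let $x\in\cN\cap\frac34B$. Distances larger than $s/4$ contribute at most $C\e/s$ to the integral defining $\cN$. Summing over dyadic scales, we find $s'\in[\e,s/4]$ with $\mu(B_{s'}(x))\geqslant cs'^4$. Apply Vitali's covering lemma.
\end{proof}

Thus $|\hZ|$, $|\hZ|^2/\hn$ and $|\mathcal F||\mathcal F^\perp|$ are $O(\e^{50})$ outside $\cN^+$. We call such terms \emph{negligible}. They can be dropped from all estimates below, because $w$ is integrable.

\begin{lemma}[Limits of rescalings]\label{lem:limit}
Consider $\Lambda$-regular balls of radii $s_j\leqslant20$, for members of the sequence with $s_j/\e_j\to\infty$. Rescale them to unit size in normal coordinates, dividing measures by $s_j^4$. Along a subsequence, on the ball of radius $10$, and on $\mathbb R^7$ if $s_j\to0$,
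\[
\mu\rightharpoonup\mu_\infty,\qquad \nu,\hn\rightharpoonup\nu_\infty,\qquad Z,\hZ\rightharpoonup8\pi S,
\]
where $S$ is an integral $4$-cycle. If $\mu_\infty=\nu_\infty$, then $S$ is calibrated and $\mu_\infty=8\pi\|S\|$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.2]{PPS}, in the form of \cite[Theorem 3.1 and Proposition 3.3]{FO}: if $m\to\infty$, the mass-renormalized energies on a ball are bounded, and $m^{-1}\int(m-|\Phi|)^2\to0$, then $Z$ subconverges in the interior to $8\pi$ times an integral cycle. The rescaled masses are $s_j/\e_j$, and the last hypothesis is Lemma~\ref{lem:pot}(a). We may use the Euclidean metric here, because $Z$ does not depend on the metric.

Next, $Z-\hZ=2d((h-f)\ip{\Psi,F})$ and $|h-f|\leqslant\e V$. By Lemma~\ref{lem:pot}(a), the rescaled primitive tends to zero in $L^1$. The last assertion follows from $\nu_\infty=8\pi\ip{S,\varphi}\leqslant8\pi\|S\|\leqslant\mu_\infty$.
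\end{proof}

\subsection{The heat flow}

Write $\alpha_t=e^{-t\Delta}\alpha$. This flow preserves closedness and commutes with pairing with $\varphi$. Put $H_r(x,y)=r^{-7}e^{-d(x,y)^2/5r^2}$. For $t=r^2\leqslant1$, the $l$th derivative of the heat kernel is $O(r^{-l}H_r)$. At distance at most $1$, the kernel on forms differs by $O(r^2H_r)$ from the scalar kernel times parallel transport. For a nonzero density $u\geqslant0$, the Weitzenb\"ock formula and Kato's inequality give
\begin{equation}\label{eq:heat}
(\partial_t+\Delta)\frac{|\alpha_t|^2}{u_t}=-2u_t\Bigl|\nabla\frac{\alpha_t}{u_t}\Bigr|^2+O\Bigl(\frac{|\alpha_t|^2}{u_t}\Bigr),\qquad
\frac{|\alpha_t|^2}{u_t}\leqslant e^{Ct}\Bigl(\frac{|\alpha|^2}{u}\Bigr)_t.
\end{equation}

\section{The defect measure and density bounds}\label{sec:3}

Let $\gamma\in(0,1)$ be the absolute constant of Lemma~\ref{lem:kernel}, and put $r_j=\e^{1-j\gamma/10}$ for $j=1,\dots,4$. Then $\e\ll r_1\ll\dots\ll r_4$ and $r_4^2\leqslant r_4^{1+\gamma}\leqslant\e$. Let $\mathscr B_s$ be the family of balls of radius $s$ centred on a maximal $s$-separated set. For $B\in\mathscr B_{r_1}$, let $\pi_B$ be a plane at the centre minimizing $\int_{10B}E_\pi$. Define the \emph{defect measure} and its weighted mass by
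\[
\lambda=\e\mu+\sum_{B\in\mathscr B_{r_1}}1_{10B}E_{\pi_B},\qquad\cA=\int w\lambda.
\]
Then $\lambda\leqslant C\mu$ and $c\e\leqslant\cA\leqslant C$. Our goal is $\cA\leqslant C\e$. Choose a Borel field $\pi(x)$, equal at each $x$ to $\pi_B$ for some $B\ni x$. Then
\begin{equation}\label{eq:pi}
E_{\pi(x)}(y)\leqslant C\lambda(y)\qquad\text{if }d(x,y)\leqslant9r_1.
\end{equation}

\begin{lemma}[Coercivity to leading order]\label{lem:coarse}
Let $B$ be $\Lambda$-regular of radius $s\in[r_2,20]$. Let $0\leqslant\phi\leqslant1$ be supported in $B$, with $|d\phi|\leqslant\Lambda/s$. Then, uniformly in $B$ and $\phi$,
\[
\int\phi(\mu-\nu)\geqslant c\int\phi\lambda-o(s^4).
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a sequence converging as in Lemma~\ref{lem:limit}. Let $\zeta=e^1\wedge e^2\wedge e^3$ be a unit simple form. Its inner product with the plane $e^1\wedge e^2\wedge(e^1\times e^2)$ is $\ip{\zeta,\varphi}$. Since $S$ is rectifiable, there is therefore a Borel field of planes $\pi'$ with $\mu_\infty-8\pi\ip{S,\pi'}=\mu_\infty-\nu_\infty$.

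Approximate $\pi'$ in $L^1(\mu_\infty)$ by a field $\pi''$ which is smooth on each of finitely many cubes with $\mu_\infty$-null boundaries. Since $r_1/s\to0$, the minimality of the $\pi_B$ gives $\int\phi\lambda\leqslant C\int\phi E_{\pi''}+o(s^4)$, where $C$ bounds the overlap of the balls $10B$. Pass to the limit, and then let $\pi''\to\pi'$.
\end{proof}

\subsection{Low density}

\begin{lemma}[Clearing]\label{lem:clear}
Given $\Lambda$ and $\eta\in(0,1]$, there is $c_\eta>0$ with the following property. Call a $\Lambda$-regular ball $B$ of radius $s\in[r_1,1]$ \emph{light} if $\mu(B)\leqslant c_\eta s^4$, and let $\Omega$ be the union of the balls $\frac12B$ with $B$ light. Then, for large $i$, every light ball $B$, and $C$ independent of $\eta$,
\[
\mu(\tfrac12B\cap\cN^+)\leqslant C\lambda(B),\qquad\int_\Omega w|\hZ|\leqslant C\eta\cA.
\]
\end{lemma}

\begin{proof}
We first show that a $C\Lambda$-regular ball $B'$ of radius $s'\geqslant\e\log^2m$ satisfies
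\begin{equation}\label{eq:iso}
\hn(\tfrac12B')\leqslant C\bigl(\mu(B')^{1/4}+\e\bigr)\mu(B')/s'.
\end{equation}
In normal coordinates write $\psi=\sum\psi_Idx^I$. Let $\phi$ be a cutoff between $\frac12B'$ and $\frac34B'$. Let $p_I$ be the function on $\mathbb R^4$ obtained by integrating $\phi\psi_I\hZ$ over the fibres of $x^I$. Since $\hZ$ is closed,
\[
\|p_I\|_{L^{4/3}}\leqslant C\|dp_I\|_{L^1}\leqslant C\mu(B')/s'.
\]
By Lemma~\ref{lem:N}(b), the fibres meeting $\cN\cap\frac34B'$ form a set of measure at most $C\mu(B')$. On this set we use H\"older's inequality. On the other fibres $\hZ=2d\varkappa$ by \eqref{eq:Chern}, and integration by parts bounds their contribution by $C\e\mu(B')/s'$. This proves \eqref{eq:iso}.

Let $B$ be light and $x\in\frac12B\cap\cN^+$. We claim that some ball $B'\subset B$ centred at $x$ has $\nu(B')\leqslant\eta^2\lambda(B')$. If not, $\mu(B')\leqslant C\eta^{-2}\nu(B')$ for all such balls, by \eqref{eq:Eprops} and \eqref{eq:pi}. Fix a small $\tau$. By \eqref{eq:iso} and Lemma~\ref{lem:pot}(c), we get $\nu(\tau B')\leqslant\tau^6\nu(B')$ whenever $B'$ is $C\Lambda$-regular, $s'\geqslant\e\log^2m$, and $s'^{-4}\mu(B')$ is small in terms of $\eta$. For small $c_\eta$ we can iterate this, starting from $B_{s/2}(x)$, and obtain
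\[
\mu(B_{s'}(x))\leqslant s'^4(s'/s)^2\qquad\text{for }\e\log^2m\leqslant s'\leqslant s/2.
\]
At every point within distance $\e\log^2m$ of $x$, the integral defining $\cN$ is then at most $C(\e/r_1)^2\log^{12}m+C\log^{-2}m$. This is less than $\epsilon_0$, contradicting $x\in\cN^+$.

Besicovitch's covering theorem now gives $\nu(\frac12B\cap\cN^+)\leqslant C\eta^2\lambda(B)$ and $\int_{\Omega\cap\cN^+}w\nu\leqslant C\eta^2\cA$. The lemma follows from $\mu\leqslant C(\nu+\lambda)$ and $|\hZ|^2\leqslant C\nu\mu$.
\end{proof}

\subsection{High density}

Let $\omega_4$ be the volume of the unit ball in $\mathbb R^4$, and put
\[
\vartheta(x,s)=\frac1{8\pi\omega_4}\int_1^2e^{c\tau^2s^2}\frac{\mu(B_{\tau s}(x))}{(\tau s)^4}\,d\tau,\qquad D(x,s)=s^{-4}\lambda(B_{2s}(x)).
\]
Fix an integer $N\geqslant\sup_{i,x}\vartheta(x,1)$. Let $s_0(x)$ be the largest $s\in[\e,1]$ with $\vartheta(x,s)\geqslant N+\frac23$, or $\e$ if there is none. For $s_0(x)\leqslant s\leqslant1$, the ball $B_s(x)$ is $CN$-regular. In this range, (F4), \eqref{eq:Eprops} and \eqref{eq:pi} give
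\begin{equation}\label{eq:mono}
s\,\partial_s\vartheta(x,s)\geqslant-C_1\sqrt{D(x,s)}.
\end{equation}

\begin{proposition}[Packing of dense balls]\label{prop:dense}
There is $L_0$ such that, if $s_0(x_j)\geqslant L_0\e$ and the balls $B_{2s_0(x_j)}(x_j)$ are disjoint, then
\[
\sum_jw(x_j)s_0(x_j)^4\leqslant C\cA.
\]
Consequently the set $\Gamma=\{s_0<L_0\e\}$ satisfies $\int_{M\setminus\Gamma}w\mu\leqslant C\cA$.
\end{proposition}

\begin{proof}
\emph{Step 1: nonintegral density forces tilt.} Put
\[
I(x,s)=\int_{s^2/4}^{s^2}\int_{B_s(x)}\mu_t|\nabla(Z_t/\mu_t)|^2\,dt.
\]
We claim that, for small $\delta_0$, one has $I(x,s)\geqslant\delta_0s^4$ under the following conditions: $\max\{s_0(x),\e/\delta_0\}\leqslant s\leqslant\delta_0$; $D(x,\cdot)\leqslant\delta_0$ on $[s,1]$; and on $[s,2s]$ the function $\vartheta(x,\cdot)$ has values in $[N+\frac13,N+\frac23]$ and oscillation at most $\delta_0$.

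If not, Lemma~\ref{lem:limit} gives a calibrated cycle $S\neq0$ in $\mathbb R^7$ such that $S_t/\|S\|_t$ is constant on an open set for some $t$. By analyticity and injectivity of the heat flow, $S$ has constant orientation. It is therefore a sum of parallel planes with positive integer multiplicities. Its function $\vartheta(0,\cdot)$ is constant on $[1,2]$, so any of these planes which meets $B_4(0)$ passes through the origin. Then $\vartheta(0,1)$ is an integer, a contradiction. Put $L_0=1/\delta_0$.

\emph{Step 2: tilt occurs at few scales.} Integrate \eqref{eq:heat} against a cutoff and use $|Z|\leqslant\mu$. For a $CN$-regular ball $B$ of radius $s\leqslant20$, this gives
\[
\int_0^{\min\{s^2,1\}}\int_B\mu_t|\nabla(Z_t/\mu_t)|^2\,dt\leqslant Cs^4.
\]
In a normal chart, call a dyadic cube of side $s$ \emph{marked} if it contains a point $x$ with $s\geqslant s_0(x)$ and $I(x,s)\geqslant\delta_0s^4$. The last estimate shows that the marked subcubes of a marked cube of side $s$ satisfy $\sum(\text{side})^4\leqslant Cs^4$. The same bound holds for the marked cubes of side at most $s$ which meet a $CN$-regular ball of radius $s$.

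Sort the latter cubes into generations by inclusion, and let $g_k$ be the sum of $(\text{side})^4$ over the $k$th generation. Then $\sum_{l\geqslant k}g_l\leqslant Cg_k$. As in the John--Nirenberg lemma, it follows that
\begin{equation}\label{eq:JN}
g_k\leqslant Ce^{-ck}s^4.
\end{equation}

\emph{Step 3: summation.} Let $x$ be one of the $x_j$. If $D(x,s)>\delta_0$ for some $s\in[s_0(x),1]$, put $r(x)=s$ and say that $x$ has type $0$.

Otherwise, by \eqref{eq:mono} there is $s'\leqslant1$ with $C_1\int_{s_0(x)}^{s'}\sqrt D\,ds/s=\frac13$. On $[s_0(x),s']$, the function $\vartheta$ has values in $[N+\frac13,N+\frac23]$ and total variation at most $1$. If $\delta_0$ is small, there is $l\geqslant1$ such that $\{2^{-l-1}<D\leqslant2^{-l}\}\cap[s_0(x),s']$ has measure at least $2^{l/4}$ for $ds/s$. Say that $x$ has type $l$, and choose $r(x)$ in this set, close to its supremum. Step 1 applies at all but boundedly many dyadic scales in $[s_0(x),r(x)]$. So $x$ lies in at least $2^{l/4}-C$ marked cubes with sides in this interval.

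Apply Vitali's lemma to the balls $B_{2r(x)}(x)$ of type $l$. We get disjoint balls $B_k$, of radii $2\varrho_k$, such that the $5B_k$ contain all the others, and $\sum_kw(B_k)\varrho_k^4\leqslant C2^l\cA$. The disjoint balls in the statement have $\mu$-measure at least $cs_0(x_j)^4$. Hence the points $x_j$ in a marked cube of side $s\geqslant s_0(x_j)$ contribute at most $Cs^4$ to $\sum s_0(x_j)^4$. Likewise, those assigned to $B_k$ contribute at most $C\varrho_k^4$. By \eqref{eq:JN}, the last bound improves to $C\exp(-c2^{l/4})\varrho_k^4$. Summing over $k$ and $l$ proves the first assertion. The second follows from Vitali's lemma.
\end{proof}

In Sections~\ref{sec:4} and~\ref{sec:5}, \emph{regular} means $\Lambda$-regular for a fixed large $\Lambda$ depending only on $N$ and $L_0$. In particular, every ball of radius at least $\e$ which meets $\Gamma$ is regular.

\section{The interaction inequality and decay of the tilt}\label{sec:4}

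\subsection{Pairs of coassociative planes}

Identify a coassociative plane $P\subset\mathbb R^7$ with its unit $4$-form, and write $\mathsf P$ for the orthogonal projection onto it. For $r>0$ put $\varrho=(|z|^2+r^2)^{1/2}$ and $\hat z=z/\varrho$.

\begin{lemma}[Interaction inequality]\label{lem:kernel}
There are absolute constants $K,c>0$ and $\gamma\in(0,1)$ with the following property. Let $p=5+\gamma$. For a coassociative plane $P'$, put $z^\perp=z-\mathsf P'z$ and
\[
\beta_{P'}=\iota_{\mathsf Y}(\psi-P'),\qquad \mathsf Y=\varrho^{-p}\Bigl(K\bigl(z+\tfrac12z^\perp\bigr)+e^{4|z^\perp|^2/\varrho^2}z^\perp\Bigr).
\]
Then $\varrho^pd\beta_{P'}$ is a smooth even function of $\hat z$ on the closed unit ball. The function $k(\hat z;P,P')=\varrho^p\ip{d\beta_{P'},P}$ vanishes for $P=P'$, and for all coassociative $P$,
\[
k(\hat z;P,P')+k(\hat z;P',P)\geqslant c|P-P'|^2.
\]
\end{lemma}

\begin{proof}
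The two $4$-planes share a unit vector $e_0$. Their intersections with $e_0^\perp\cong\mathbb C^3$ are special Lagrangian of the same phase \cite{HL}. Diagonalizing in $\mathrm{SU}(3)/\mathrm{SO}(3)$, we find an orthonormal basis $e_0,e_j,f_j$ and angles with $\theta_1+\theta_2+\theta_3=0$ such that
\[
P=e_0\wedge\bigwedge_{j=1}^3(c_je_j+s_jf_j),\qquad P'=e_0\wedge\bigwedge_{j=1}^3(c_je_j-s_jf_j).
\]
Here $c_j=\cos\frac{\theta_j}2$ and $s_j=\sin\frac{\theta_j}2$. Put $C_j=\cos\theta_j$, $S_j=\sin\theta_j$, and $\kappa_j=\cos(\theta_k-\theta_l)$ for $\{j,k,l\}=\{1,2,3\}$. Then $2C_kC_l=C_j+\kappa_j$, and
\[
q:=\tfrac12|P-P'|^2=1-C_1C_2C_3,\qquad\tr\bigl(\mathsf P(1-\mathsf P')\bigr)=\sum S_j^2=2q.
\]
Write $\hat z=x_0e_0+\sum(x_je_j+y_jf_j)$, $v=(1-\mathsf P')\hat z$ and $v'=(1-\mathsf P)\hat z$.

Since $P$ is calibrated, $\ip{d\iota_{\mathsf Y}\psi,P}=\operatorname{div}_P\mathsf Y$ for every vector field $\mathsf Y$. Also $\iota_{z^\perp}P'=0$. Hence the fields $\varrho^{-p}z$ and $\varrho^{-p}G(|v|^2)z^\perp$ contribute to $k$, respectively,
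\begin{gather}
4q-p\bigl(|\mathsf P\hat z|^2-\ip{\iota_{\hat z}P,\iota_{\hat z}P'}\bigr),\label{eq:k1}\\
2qG-\bigl(\tfrac p2G+|v|^2G'\bigr)\bigl(|v-v'|^2+|v|^2-|v'|^2\bigr)+2G'|\mathsf Pv|^2.\label{eq:k2}
\end{gather}
Both vanish for $P=P'$, for every $p$. Their symmetric parts in $(P,P')$, and the $p$-derivatives of these, therefore vanish to second order there and are $O(q)$. So it suffices to prove the inequality for $p=5$, and then take $\gamma$ small.

The symmetric part of the bracket in \eqref{eq:k1} is
\[
qx_0^2+\sum_j\bigl(c_j^2(1-C_kC_l)x_j^2+s_j^2(1+C_kC_l)y_j^2\bigr),
\]
and $|v-v'|^2=\sum S_j^2(x_j^2+y_j^2)$. Taking $G=\frac12$, we find that the symmetric part of the contribution of $\varrho^{-5}(z+\frac12z^\perp)$ is $5q(1-|\hat z|^2)+5\mathsf D$, where
\[
\mathsf D=\frac14\sum_j\Bigl((1-C_j)(1+\kappa_j)x_j^2+(1+C_j)(1-\kappa_j)y_j^2\Bigr)\geqslant0.
\]
It remains to show that for $G(\tau)=e^{4\tau}$ the symmetric part of \eqref{eq:k2} is at least $\frac7{16}q-C\mathsf D$. We can then take $K=C$.

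The coefficients of $x_j^2$ and $y_j^2$ in $\mathsf D$ add up to $\frac12(1-C_j\kappa_j)\geqslant\frac14S_j^2$. Hence $S_j^2x_j^2y_j^2\leqslant8\mathsf D$, and so
\[
|v|^2-|v'|^2=2\sum S_jx_jy_j\quad\text{and}\quad|\mathsf Pv|^2-|\mathsf P'v'|^2=2\sum S_j^3x_jy_j
\]
are $O(\sqrt{\mathsf D})$. These quantities are antisymmetric in $(P,P')$. They enter the symmetric part of \eqref{eq:k2} only quadratically, so dropping them costs $O(\mathsf D)$.

Let $\mathbb E$ be the expectation for the probability measure with mass $x_j^2$ at $\tau=s_j^2$, mass $y_j^2$ at $\tau=c_j^2$, and the remaining mass at $\tau=0$. Then
\begin{gather*}
\tfrac12(|v|^2+|v'|^2)=\mathbb E\tau=:\bar\tau,\qquad|v-v'|^2=\mathbb E[4\tau(1-\tau)],\\
\tfrac12(|\mathsf Pv|^2+|\mathsf P'v'|^2)=\mathbb E[4\tau^2(1-\tau)].
\end{gather*}
Let $\mathsf d$ be the coefficient in $\mathsf D$ belonging to an atom $\tau$, with $\mathsf d=0$ for the remaining mass. From $q=1-\frac12C_j(C_j+\kappa_j)$ we get $\tau q=\tau(1-\tau)(1+2\tau)+(2\tau-1)\mathsf d$. Thus
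\[
4\tau(1-\tau)=q\,\mathsf s(\tau)+O(\mathsf d),\qquad \mathsf s(\tau)=\frac{4\tau}{1+2\tau}.
\]
Since $\mathsf s$ is increasing, $\mathbb E[\tau\mathsf s]\geqslant\bar\tau\,\mathbb E\mathsf s$. Also $0\leqslant\mathbb E\mathsf s\leqslant4\bar\tau$. Up to $O(\mathsf D)$, the symmetric part of \eqref{eq:k2} is therefore
\begin{align*}
qe^{4\bar\tau}\bigl(2-(\tfrac52+4\bar\tau)\mathbb E\mathsf s+8\mathbb E[\tau\mathsf s]\bigr)
&\geqslant qe^{4\bar\tau}\bigl(2-(\tfrac52-4\bar\tau)\mathbb E\mathsf s\bigr)\\
&\geqslant q\min\{2,\,2-10\bar\tau+16\bar\tau^2\}\geqslant\tfrac7{16}q.\qedhere
\end{align*}
\end{proof}

\subsection{The tangential curvature}

To apply Lemma~\ref{lem:kernel} to $\hZ$, we need $\hZ$ to be simple up to an error which is quadratic in the excess. Let $F^{tt}$ be the restriction of $F$ to the kernel of $\pi(x)$, and put
\[
Y=\e|\widehat a||F^{tt}|\leqslant C\mu.
\]
The components of $\hZ$ with at least two tangential indices are $O(\lambda+Y)$. Since $\ip{\hZ,\varphi}=\hn$, the purely normal component is $\hn\pi+O(\lambda+Y)$. The remaining component is $\hn\dot\pi$, where $\dot\pi$ is tangent to the Grassmannian of unit simple forms and $\hn|\dot\pi|^2\leqslant C\lambda$ by \eqref{eq:hat}. Exponentiating $\dot\pi$ gives a Borel field of rotations $O(x)\in\mathrm{SO}(T_xM)$ with
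\begin{equation}\label{eq:simple}
|\hZ-\hn\,O\pi|\leqslant C(\lambda+Y),\qquad\hn|O-1|^2\leqslant C\lambda.
\end{equation}
The term $Y$ is only linear in $F^{tt}$. The next lemma shows that its integral is nevertheless quadratic.

For $r_1\leqslant s\leqslant1$ and $B\in\mathscr B_s$, let $\pi^B$ be a plane minimizing $\int_{100B\cap\cN^+}E_\pi$. Denote the minimum by $\cT(B)$, and define the \emph{tilt} $\cT(s)=\sum_{B\in\mathscr B_s}w(B)\cT(B)$.

\begin{lemma}[Tangential curvature]\label{lem:Y}
With $s$ ranging over the dyadic numbers in $[r_1,1]$,
\[
\int wY\leqslant C\cA+C\sum_s\frac\e s\,\cT(s).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:dense} we need only integrate over $\Gamma$.

\emph{Step 1: a pointwise bound.} Fix $x$. Extend an orthonormal basis $e_1,\dots,e_4$ of $\ker\pi(x)$ by radial parallel transport, and put $\mathsf f=(F(e_j,e_k))_{j<k\leqslant4}$ and $d=d(x,\cdot)$. The brackets in the $(j,k)$ component of \eqref{eq:Weitz} are $[F_{jl},F_{kl}]$ and $[a_j,a_k]$. Each factor has a tangential index, so these brackets are $O(mE_{\pi(x)})$. They are negligible outside $\cN^+$. Thus
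\[
\nabla^*\nabla\mathsf f=-|\Phi|^2\mathsf f^\perp+\mathsf r+\nabla^*J,\qquad|\mathsf r|\leqslant C(mE_{\pi(x)}1_{\cN^+}+|F|+1),\qquad|J|\leqslant Cd|F|.
\]
Let $\phi=(1+|\mathsf f|^2)^{1/2}$ and $\mathsf n=\mathsf f/\phi$. Then $\Delta\phi=\ip{\mathsf n,\nabla^*\nabla\mathsf f}-\ip{\nabla\mathsf n,\nabla\mathsf f}$ and $\ip{\nabla\mathsf n,\nabla\mathsf f}\geqslant|\nabla\mathsf n|^2$. Hence $\Delta\phi\leqslant|\mathsf r|+|J|^2+d^*\ip{\mathsf n,J}$. Test this against a truncated Green function, and use $d^{-5}|F|\leqslant d^{-7/2}|F|^2+d^{-13/2}$. This gives
\begin{equation}\label{eq:Ftt}
|F^{tt}|(x)\leqslant C+Cm\int_{B_1(x)}\bigl(d^{-5}E_{\pi(x)}1_{\cN^+}+d^{-7/2}\mu\bigr).
\end{equation}

\emph{Step 2: the measure $\alpha=m|\widehat a|1_\Gamma$.} From $\Delta|\Phi|^2=-2|a|^2$ we have $\int_{B_s}|a|^2\leqslant Cm^2s^5$, so $\alpha(B_s)\leqslant Cm^2s^6$.

Let $x\in\Gamma$ and $d_x=\e+\min\{1,d(x,\cN)\}$. Lemma~\ref{lem:N}(a) gives $\alpha(B_\e(x))\leqslant C\e^4e^{-cmd_x}$. Suppose this is not negligible. For a large constant $L$, the ball $B_{Ld_x}(x)$ then lies in $\cN^+$. By regularity, its complement contributes at most $\epsilon_0/2$ to the integral defining $\cN$ at a point of $\cN$ nearest to $x$. Hence $\mu(B_{Ld_x}(x))\geqslant c\e^4$, and up to a negligible term
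\begin{equation}\label{eq:alpha}
\alpha(B_\e(x))\leqslant C\int_{\cN^+}e^{-cm\,d(x,\cdot)}\mu.
\end{equation}
Summing over an $\e$-net in $\Gamma$ gives $\int w\alpha\leqslant C$, and $\alpha(B_s)\leqslant Cs^4$ for $\e\leqslant s\leqslant1$. So on every unit ball, with $d$ the distance to its centre, $\int d^{-5}\alpha\leqslant Cm$ and $\int d^{-7/2}\alpha\leqslant C$.

\emph{Step 3: integration.} On $\Gamma$ we have $Y=\e^2|F^{tt}|\alpha$. Insert \eqref{eq:Ftt}. The constant term and the term $d^{-7/2}\mu$ contribute $C\e$. By \eqref{eq:pi}, the part $d\leqslant2r_1$ of the remaining term contributes $C\cA$. By \eqref{eq:Eprops} and regularity, the part with $s/2<d\leqslant s$ and $x\in B\in\mathscr B_s$ contributes at most
\[
Cw(B)\frac\e s\Bigl(\cT(B)+\int_B(|\pi-\pi^B|^2+s^4)\alpha\Bigr).
\]
By \eqref{eq:alpha}, \eqref{eq:Eprops} and \eqref{eq:pi}, the integral is at most $C(\cT(B)+\lambda(4B)+s^4\mu(4B))$. Now sum over $B$ and $s$.
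\end{proof}

\subsection{Decay of the tilt}

\begin{proposition}[Tilt decay]\label{prop:tilt}
One has $\int wY\leqslant C\cA$, and $\cT(r)\leqslant C(r^{1+\gamma}+\cA)$ for $r_1\leqslant r\leqslant1$.
\end{proposition}

\begin{proof}
Put $\lambda_1=\lambda+Y+1_{M\setminus\Gamma}\mu$ and $\cA_1=\int w\lambda_1$. We shall prove
\begin{equation}\label{eq:tilt}
\cT(r)\leqslant C(r^{1+\gamma}+\cA_1).
\end{equation}
Lemma~\ref{lem:Y} and Proposition~\ref{prop:dense} then give $\cA_1\leqslant C\cA+C(\e/r_1)\cA_1$, and the proposition follows. We may assume $r\leqslant10^{-4}$.

\emph{Step 1: a two-point estimate.} For $x'\in\Gamma$, take the form of Lemma~\ref{lem:kernel} with $P'=*\pi(x')$ and rotate it by $O(x')$. Transfer it to $M$ by $\exp_{x'}$, and cut it off radially between distances $\frac12$ and $1$. Call the result $\beta_{x'}$. Since $\hZ$ is closed,
\[
\int_\Gamma w(x')\hn(x')\int_M\hZ\wedge d\beta_{x'}=0.
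\]
By regularity, $\int_\Gamma\varrho^{-p}\hn\leqslant Cr^{4-p}$ and $\int_\Gamma\varrho^{2-p}\hn\leqslant C$ on every unit ball. So the cutoff and the nonflatness of the normal coordinates cost $O(1)$. By \eqref{eq:simple}, replacing $\hZ$ by $1_\Gamma\hn\,O\pi$ costs $O(r^{4-p}\cA_1)$.

What remains is the integral of $w(x')\varrho^{-p}\tilde k\,\hn(x)\hn(x')$ over pairs in $\Gamma$ at distance at most $\frac12$. Here $\tilde k$ is a smooth function of $\hat z$ and of the data $(\pi,O)$, $(\pi',O')$ at the two points. It is even in $\hat z$ and vanishes when the data agree. Its symmetrization in the data thus vanishes to second order there. By Lemma~\ref{lem:kernel}, the symmetrization is at least
\[
c|\pi-\pi'|^2-C|O-1|^2-C|O'-1|^2.
\]
Symmetrizing the integral in $x,x'$ produces one more error, bounded by the integral of $Cw\varrho^{1-p}|\tilde k|\hn\hn$. By Young's inequality, it is absorbed at a cost $O(1+r^{4-p}\cA_1)$. Using \eqref{eq:simple} again and multiplying by $r^{p-4}$, we obtain
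\begin{equation}\label{eq:two}
r^{-4}\iint_{\Gamma\times\Gamma,\ d\leqslant10^3r}w\,|\pi(x)-\pi(x')|^2\,\hn(x)\hn(x')\leqslant C(r^{1+\gamma}+\cA_1).
\end{equation}

\emph{Step 2: from pairs to planes.} Call a ball $B$ of radius $s\in[r_1,\frac12]$ \emph{heavy} if $\hn(\Gamma\cap4B)\geqslant c_1s^4$. In that case $\mu(B)\leqslant C\hn(\Gamma\cap4B)$ by regularity. If $c_1$ is small and $B$ is not heavy, then
\begin{equation}\label{eq:notheavy}
\mu(B\cap\cN^+)\leqslant C\lambda_1(4B).
\end{equation}
This is clear if $B$ misses $\Gamma$. If $2B$ is light, for $\eta=1$, it follows from Lemma~\ref{lem:clear}. Otherwise Lemma~\ref{lem:pot}(b) gives $cs^4\leqslant\mu(2B)\leqslant C(\lambda+\hn)(4B)+C\e s^3$, and hence $\lambda_1(4B)\geqslant cs^4\geqslant c\mu(B)$.

Let $B\in\mathscr B_r$. If $100B$ is not heavy, then $\cT(B)\leqslant C\lambda_1(400B)$. If it is heavy, averaging over $x'$ gives a plane $\pi_0$ with
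\[
\int_{\Gamma\cap400B}|\pi-\pi_0|^2\hn\leqslant Cr^{-4}\iint_{(\Gamma\cap400B)^2}|\pi(x)-\pi(x')|^2\hn\hn+Cr^4\mu(400B).
\]
Cover $100B$ by balls $B'\in\mathscr B_{r_1}$. If $B'$ is not heavy, use \eqref{eq:notheavy}. If it is heavy, use \eqref{eq:Eprops} to compare $\pi_0$ with $\pi_{B'}$, and $\pi_{B'}$ with $\pi$. In both cases
\[
\int_{B'\cap\cN^+}E_{\pi_0}\leqslant C\int_{\Gamma\cap4B'}|\pi-\pi_0|^2\hn+C(\lambda_1+r^4\mu)(4B').
\]
Summing and using \eqref{eq:two} proves \eqref{eq:tilt}.
\end{proof}

\section{Coercivity of the imbalance}\label{sec:5}

\subsection{Two integral identities}

The first identity removes the Coulomb tail of the fields.

\begin{lemma}[Localized Bogomolny inequality]\label{lem:tail}
Let $\xi$ be a smooth $3$-form with bounded derivatives and $|\xi|\leqslant1$. Let $\chi\geqslant0$ and its first two derivatives be $O(\sqrt w)$. Then
\[
\int\chi^2(\mu-\nu)\geqslant\frac12\int\chi^2E_\xi+\int\chi^2\ip{\hZ,\xi-\varphi}-C\e\int V^2\mathcal R,
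\]
where $\mathcal R=\chi^2\bigl(1+|\nabla\xi|^2+\bigl|\Delta|\xi|^2\bigr|\bigr)+|\nabla\chi|^2+\chi|\nabla^2\chi|$.
\end{lemma}

\begin{proof}
We have $\mu-\nu=E_\xi+\ip{Z,\xi-\varphi}$. Put $U=V-m(1-h^2)$. Then $0\leqslant U\leqslant\e V^2$ and $\Delta U=\hn-\nu$, so $|\int\chi^2\ip{Z-\hZ,\varphi}|\leqslant C\e\int V^2\mathcal R$.

Next, $Z-\hZ=d\mathsf b$ with $\mathsf b=2(h-f)\ip{\Psi,F}$, and $dU=2(h-f)\ip{\Psi,a}$. By \eqref{eq:E},
\[
|\mathsf b-\iota_{\nabla U}\xi|+|dU\wedge\xi|\leqslant CV(\e E_\xi)^{1/2}.
\]
Write $\approx$ for equality up to $C\e\int V^2\mathcal R$ plus an arbitrarily small multiple of $\int\chi^2E_\xi$. With $\xi'=\chi\xi$,
\[
\int\chi^2\ip{Z-\hZ,\xi}\approx\int\ip{\iota_{\nabla U}\xi,d^*(\chi^2\xi)}=\int\ip{\iota_{\nabla U}\xi',d^*\xi'}-\int\chi\ip{\iota_{\nabla U}\xi,\iota_{\nabla\chi}\xi}.
\]
The last integrand equals $\chi|\xi|^2\ip{dU,d\chi}-\chi\ip{dU\wedge\xi,d\chi\wedge\xi}$. After integrating the first term by parts, its integral is $\approx0$. Finally, pairing the Weitzenb\"ock formula for $\xi'$ with $U\xi'$ gives
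\[
\int\ip{\iota_{\nabla U}\xi',d^*\xi'}=\int\ip{dU\wedge\xi',d\xi'}-\frac12\int U\Delta|\xi'|^2+\int U\cdot O(|\nabla\xi'|^2+|\xi'|^2)\approx0.\qedhere
\]
\end{proof}

The second identity removes the negative contribution of bound clusters. For a $3$-form $b$ in the hyperplane $\ip{b,\varphi}=1$, define an endomorphism $A=A(b)$ by
\[
\theta(Ae)\vol=b\wedge\theta\wedge\iota_e\psi
\]
for covectors $\theta$ and vectors $e$. Fix a compactly supported cutoff $\mathsf g(b)$, equal to $1$ for $|b|\leqslant2$, and put $\mathsf N(b)=\frac12\mathsf g(b)(A-A^2)$. For a plane $\pi$, let $\Pi_\pi$ be the projection onto its normal directions.

\begin{lemma}[Nonsimple part of a closed form]\label{lem:cluster}
\textup{(a)} $\mathsf N$ vanishes on simple forms. There is $c_0>0$ such that, if $|b-\pi|\leqslant c_0$ and $b$ has distance $d$ from the simple forms in the hyperplane, then
\[
\max_{\text{planes }\pi'}\ip{b,\pi'-\varphi}+\tr(\Pi_\pi\mathsf N(b))\geqslant-C|b-\pi|\,d.
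\]
\textup{(b)} Let $u>0$, let $ub$ be closed and bounded with its derivatives, and let $\kappa'>0$ be a constant. Then, for $\chi$ as above,
\[
\Bigl|\int\chi^2u\tr\bigl(\mathsf N(b)\nabla^2\log(u+\kappa')\bigr)\Bigr|\leqslant C\int\chi^2u(1+|\nabla b|^2)+C\int|\nabla\chi^2||\nabla(ub)|.
\]
\end{lemma}

\begin{proof}
(a) If $b$ is simple, then $A$ has image in $\ker b$ and is the identity on $\ker b$. So $A^2=A$. The left-hand side of the inequality is smooth near $b=\pi$. It is nonnegative on simple forms, by the observation in the proof of Lemma~\ref{lem:coarse}. It therefore suffices to show that its differential vanishes at $\pi$.

Every term of $\psi-*\pi$ has two normal indices, so $\tr(\Pi_\pi A)=2\ip{b,\varphi-\pi}$. Since $A(\pi)=1-\Pi_\pi$, the function $\tr(\Pi_\pi A^2)$ is stationary at $\pi$. The differential is thus $(\pi-\varphi)+(\varphi-\pi)=0$.

(b) Since $ub$ is closed and $\psi$ is parallel, $\nabla_j(uA_{je})=0$. Write $\mathsf N=A\mathsf B$, with $\mathsf B=\frac12\mathsf g(b)(1-A)$. Let $\mathsf u=\mathsf u(u)$ be the primitive of $u/(u+\kappa')$ vanishing at $0$. Then $0\leqslant\mathsf u\leqslant u$ and $\nabla_j(\mathsf uA_{je})=(\mathsf u-u\mathsf u')\nabla_jA_{je}$. We integrate by parts three times. Up to curvature terms and terms containing $\nabla\chi^2$, the integral equals
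\begin{align*}
-\int\chi^2\nabla_l\mathsf u\,A_{je}\nabla_j\mathsf B_{el}
&=\int\chi^2\mathsf u\bigl(\nabla_lA_{je}\nabla_j\mathsf B_{el}+A_{je}\nabla_j\nabla_l\mathsf B_{el}\bigr)\\
&=\int\chi^2\bigl(\mathsf u\nabla_lA_{je}\nabla_j\mathsf B_{el}-(\mathsf u-u\mathsf u')\nabla_jA_{je}\nabla_l\mathsf B_{el}\bigr).
\end{align*}
On the support of $\mathsf g(b)$, the matrix $A$ is bounded and $|\nabla u|+u|\nabla b|\leqslant C|\nabla(ub)|$. So all terms have the stated bound.
\end{proof}

\subsection{The coercivity estimate}

\begin{theorem}[Coercivity]\label{thm:coercive}
One has $\cA\leqslant C\int w(\mu-\nu)+C\e$.
\end{theorem}

\begin{proof}
We choose parameters $\eta_0,\kappa,\eta,L,\delta$ in this order. Constants $C,c$ are independent of them. The constant $C_\kappa$ depends only on $\kappa$, while $C'$ and the $o(1)$ terms may depend on all of them. Light balls and the set $\Omega$ are those of Lemma~\ref{lem:clear} for this $\eta$. By (F2) and (F3), $\Omega$ contains the $10$-neighbourhood of $\{\rho\geqslant R\}$ for large $i$.

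We work at a scale $r\in[r_2,r_3]$, with $t=r^2$. Averages in $r$ are taken for $dr/r$, whose total mass is $\ell=\frac\gamma{10}\log m$. We write $\bar o(\cA)$ for a nonnegative function of $r$ whose average is $o(\cA)$.

\emph{Step 1: exceptional balls.} Put
\[
\lambda^*=\lambda+Y+\sum_{B\in\mathscr B_{r_4}}1_{100B\cap\cN^+}E_{\pi^B}.
\]
Since $r_4^{1+\gamma}\leqslant\e$, Proposition~\ref{prop:tilt} gives $\int w\lambda^*\leqslant C\cA$. Let $s^*(x)$ be the largest $s\in[r_1,1]$ such that $s\leqslant s_0(x)$ or $\lambda^*(B_s(x))\geqslant\delta s^4$, or $r_1$ if there is none. Vitali's lemma gives disjoint balls $B_{2s_j}(x_j)$, with $s_j=s^*(x_j)>r_1$, such that each $x$ with $s^*(x)>r_1$ lies in some $B_{10s_j}(x_j)$ with $s^*(x)\leqslant2s_j$. These balls are regular. By disjointness and Proposition~\ref{prop:dense},
\begin{equation}\label{eq:pack}
\sum_jw(x_j)s_j^4\leqslant C'\cA.
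\end{equation}
Let $\chi_j$ be a cutoff between $B_{10s_j}(x_j)$ and $B_{20s_j}(x_j)$, and put
\[
\chi=\sqrt w\prod_{s_j\geqslant r/2}(1-\chi_j).
\]
For $x\in\spt\chi$ we have $s^*(x)<r$. That is,
\begin{equation}\label{eq:good}
B_r(x)\text{ is regular and }\lambda^*(B_s(x))\leqslant\delta s^4\text{ for }r\leqslant s\leqslant1.
\end{equation}

Telescope the product in order of decreasing radius. This gives $w-\chi^2=\sum\phi_j$, where $\phi_j\geqslant0$ is supported in $B_{20s_j}(x_j)$. Balls of comparable radius have bounded overlap, so $|d\phi_j|\leqslant Cw(x_j)/s_j$. By Lemma~\ref{lem:coarse} and \eqref{eq:pack},
\begin{equation}\label{eq:outer}
\int(w-\chi^2)(\mu-\nu)\geqslant c\int(w-\chi^2)\lambda-o(\cA).
\end{equation}
The variation of $\chi^2$ at scale $r$ is harmless. Using Lemma~\ref{lem:clear} where $w$ varies, we get
\begin{multline}\label{eq:commute}
\iint\bigl(|\chi^2(x)-\chi^2(y)|+r|\nabla\chi^2|(x)\bigr)H_r(x,y)|\hZ|(y)\\
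\leqslant C\sum_{s_j\geqslant r/2}\frac r{s_j}w(x_j)s_j^4+o(\cA)=\bar o(\cA).
\end{multline}

\emph{Step 2: the smoothed charge.} Put $u=\hn_t>0$ and $b=\hZ_t/u$. Let $\pi^0(x)$ be a Borel choice among the planes $\pi^B$ with $x\in B\in\mathscr B_{r_4}$. We claim that
\begin{equation}\label{eq:incr}
t\int wu|\nabla b|^2=\bar o(\cA).
\end{equation}
Integrate \eqref{eq:heat} against $w$ up to time $t'=r_3^2$, and use $|\hZ_{t'}|^2/\hn_{t'}\geqslant2\ip{\hZ_{t'},\pi^0}-\hn_{t'}$. This gives
\[
2\int_0^{t'}\!\!\int wu|\nabla b|^2\,dt\leqslant\int w\Bigl((|\hZ|^2/\hn)_{t'}-2\ip{\hZ_{t'},\pi^0}+\hn_{t'}\Bigr)+Ct'.
\]
Up to errors with integral $O(r_4^2)$, the bracket at $x$ is the heat average of $|\hZ-\hn\pi^0(x)|^2/\hn$. By \eqref{eq:hat}, the right-hand side is at most $C\cA$. Dividing by $\ell$ proves \eqref{eq:incr}.

Put $\lambda'=\min\{\lambda^*,|\hZ|\}$ and $\tilde\lambda(x)=\int H_r(x,\cdot)\lambda'+\e^{40}$. Within distance $r_4$ of $x$, \eqref{eq:simple} and \eqref{eq:Eprops} give
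\[
|\hZ-\hn O\pi|+\hn|O\pi-\pi^0(x)|^2\leqslant C\lambda',
\]
up to negligible terms. Expand $O\pi$ to first order at $\pi^0(x)$ and average with the heat kernel. The holonomy errors are covered by $r_4^2|\hZ|\leqslant C\lambda'$. We obtain
\[
\hZ_t=u\pi^0+\dot Z+O(\tilde\lambda),\qquad|\dot Z|^2\leqslant Cu\tilde\lambda,
\]
where $\dot Z$ is tangent to the Grassmannian at $\pi^0$. This has three consequences. First, $|\ip{\hZ_t,\pi^0-\varphi}|\leqslant C\tilde\lambda$. Second, $u\min\{1,|b-\pi^0|^2\}\leqslant C\tilde\lambda$. Third, where $|b-\pi^0|\leqslant c_0$, the distance $d$ in Lemma~\ref{lem:cluster}(a) is at most $C\tilde\lambda/u$. In particular $u|\mathsf N(b)|\leqslant C\tilde\lambda$ everywhere.

Where $u\geqslant\kappa r^{-3}$ and $|b-\pi^0|\leqslant c_0$, let $\bar\pi$ be the plane nearest to $b$. Elsewhere put $\bar\pi=\pi^0$. Then
\begin{equation}\label{eq:barpi}
|\bar\pi-\pi^0|^2\leqslant C_\kappa r^3\tilde\lambda.
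\end{equation}
Define
\[
\Pi=-2t\nabla^2\log(u+\kappa r^{-3}),\qquad\mathfrak e=|\Pi-\Pi_{\pi^0}|+\min\{1,|b-\pi^0|\}+1_{\{u<\kappa r^{-3}\}}.
\]
Lemma~\ref{lem:cluster}(a) and the three consequences give, at every point,
\[
\ip{\hZ_t,\bar\pi-\varphi}+u\tr(\Pi\mathsf N(b))\geqslant-C\tilde\lambda\mathfrak e.
\]
By Lemma~\ref{lem:cluster}(b), \eqref{eq:incr} and \eqref{eq:commute}, it follows that
\begin{equation}\label{eq:inner0}
\int\chi^2\ip{\hZ_t,\bar\pi-\varphi}\geqslant-C\int\chi^2\tilde\lambda\mathfrak e-\bar o(\cA).
\end{equation}
By \eqref{eq:good}, $\mathfrak e\leqslant C_\kappa$ on $\spt\chi$. From now on we truncate $\mathfrak e$ at this value.

\emph{Step 3: clusters are isolated at most scales.} We claim that $\kappa$ can be chosen in terms of $\eta_0$ so that the following holds for every $\eta$, once $L$ and $i$ are large and $\delta$ is small. If $y\in\spt\chi\setminus\Omega$ and
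\begin{equation}\label{eq:pinch}
\vartheta(y,Lr)-\vartheta(y,r)\leqslant1/L,
\end{equation}
then $\int H_r(y,\cdot)\mathfrak e\leqslant\eta_0$.

To see this, take a sequence with $L,i\to\infty$ and $\delta\to0$, and rescale $B_r(y)$. By \eqref{eq:good} and Lemma~\ref{lem:limit}, the limit $S$ is calibrated and has the constant orientation $\lim\pi^0$. It is nonzero, since $B_r(y)$ is not light. By \eqref{eq:pinch}, its density ratio at the origin is constant at large radii. So $S$ is a single plane through the origin, of integer multiplicity $k\in[1,C]$. Hence $b\to\lim\pi^0$ and
\[
r^3u\to u_\infty=8\pi k(4\pi)^{-3/2}e^{-|z^\perp|^2/4},
\]
smoothly on compact sets. Now $-2\nabla^2\log(u_\infty+\kappa)$ is $O(1+|z|^2)$ uniformly in $\kappa$, and it tends to the normal projection as $\kappa\to0$. The claim follows by dominated convergence.

For $s\geqslant s^*(y)$, the function $\vartheta(y,s)$ is bounded, and $s\partial_s\vartheta\geqslant-C\sqrt\delta$ by \eqref{eq:mono} as long as $s\leqslant\frac12$. So the scales $r>s^*(y)$ at which \eqref{eq:pinch} fails form a fraction at most $CL\log L\,(\sqrt\delta+1/\ell)$ of $[r_2,r_3]$.

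By \eqref{eq:commute}, $\int\chi^2\tilde\lambda\mathfrak e\leqslant\int\chi^2(y)\lambda'(y)\int H_r(y,\cdot)\mathfrak e+\bar o(\cA)$. We use Lemma~\ref{lem:clear} for $y\in\Omega$, and the preceding two paragraphs for $y\notin\Omega$. The average of this quantity is then at most
\[
\bigl(C\eta_0+C_\kappa\eta+C_\kappa L\log L\sqrt\delta+o(1)\bigr)\cA.
\]
Choose $\eta\leqslant\eta_0$, then $L$, and then $\delta$ so that this is at most $C\eta_0\cA$. We also require $\delta$ to be small compared with $c_\eta$. We can now fix one scale $r$ at which this quantity and all the terms $\bar o(\cA)$ above are at most $C\eta_0\cA$.

Let $\mathsf k(y,x)$ be the scalar heat kernel at time $t$, cut off at distance $1$ and normalized to have integral $1$ in $x$. Put $\bar\xi(y)=\int\mathsf k(y,x)\bar\pi(x)\,dx$. Then \eqref{eq:inner0} and \eqref{eq:commute} give
\begin{equation}\label{eq:inner}
\int\chi^2\ip{\hZ,\bar\xi-\varphi}\geqslant-C\eta_0\cA.
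\end{equation}

\emph{Step 4: extension to the Coulomb region.} The function
\[
\mathsf R(x)=\max\bigl\{r,\ \sup\{s/2-d(x,y):B_s(y)\text{ is light}\}\bigr\}
\]
is $1$-Lipschitz. Cover $M$ by balls $Q$ of radius $\mathsf R(x_Q)/10$ and centre $x_Q$, such that the balls $2Q$ have bounded overlap. Take a subordinate partition of unity with $|\nabla^l\phi_Q|\leqslant C\mathsf R^{-l}$.

If $\mathsf R(x_Q)=r$, put $\xi_Q=\bar\xi$. Otherwise $2Q\subset\Omega$, and we put $\xi_Q=\pi^{B_Q}$, where $x_Q\in B_Q\in\mathscr B_s$ and $s\in[\mathsf R(x_Q),2\mathsf R(x_Q))$ is dyadic. Let $\xi=\sum\phi_Q\xi_Q$. This is a convex combination of planes, and it equals $\bar\xi$ outside $\Omega$. By Lemma~\ref{lem:clear}, \eqref{eq:inner} also holds for $\xi$.

We now estimate the error in Lemma~\ref{lem:tail}. Let $x\in\spt\chi$ and $\mathsf R=\mathsf R(x)\leqslant\frac16$. The ball $B_{3\mathsf R}(x)$ is regular and is not light. By \eqref{eq:good} and Lemma~\ref{lem:pot}(b), $\hn(B_{6\mathsf R}(x))\geqslant\mathsf R^4/C'$, and so
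\begin{equation}\label{eq:lower}
\mu(B_{6\mathsf R}(x)\cap\cN^+)\geqslant\mathsf R^4/C'.
\end{equation}
Let $\mathsf t(x)$ be the sum of the $\cT(B_Q)$ over the balls $Q\ni x$ of the second kind. If $x$ also lies in a ball of the first kind, add $\int e^{-d(x,\cdot)/r}\lambda^*$ to it. By \eqref{eq:Eprops}, \eqref{eq:lower} and \eqref{eq:barpi}, the planes averaged in $\xi(x)$ have mean square deviation at most $C'(\mathsf R^2+\mathsf R^{-4}\mathsf t)$. The same holds if the weights are replaced by the absolute values of their first two scaled derivatives. Moreover, $1-|\xi|^2$ is half the mean of $|\pi-\pi'|^2$ over pairs of these planes. Hence on $\spt\chi$,
\[
\mathsf R^2\bigl(1+|\nabla\xi|^2+\bigl|\Delta|\xi|^2\bigr|\bigr)\leqslant\min\bigl\{C,\ C'(\mathsf R^2+\mathsf R^{-4}\mathsf t)\bigr\}.
\]
This is trivially true also where $\mathsf R>\frac16$.

By \eqref{eq:lower}, the balls $Q$ of a given dyadic size $s$ which meet $\spt\chi$ satisfy $\sum w(Q)s^4\leqslant C'$. For those with $\mathsf R(x_Q)\leqslant2r$ we use Lemma~\ref{lem:pot}(a). By Proposition~\ref{prop:tilt}, they contribute $o(\cA)$ to the part of $\e\int V^2\mathcal R$ containing $\chi^2$. For the others we use Lemma~\ref{lem:pot}(b). They contribute at most
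\[
C\int_\Omega w\hn+C'\sum_{s\geqslant r}\frac\e s\bigl(s^2+\cT(s)\bigr)\leqslant C\eta\cA+C'\e+o(\cA).
\]
The terms of $\mathcal R$ containing derivatives of $\chi$ are at most $Cw(1_{\{\rho\geqslant R\}}+\sum_js_j^{-2}1_{B_{20s_j}(x_j)})$. They obey the same bound, by Lemma~\ref{lem:pot}, Lemma~\ref{lem:clear} and \eqref{eq:pack}. Lemma~\ref{lem:tail} now yields
\begin{equation}\label{eq:almost}
\int\chi^2(\mu-\nu)\geqslant\frac12\int\chi^2E_\xi-C\eta_0\cA-C'\e.
\end{equation}

\emph{Step 5: conclusion.} The density $E_\xi$ is the average of the nonnegative densities $E_\pi$ over the planes defining $\xi$. The weights in this average vary at scale at least $r\gg r_1$. So for $B\in\mathscr B_{r_1}$ they dominate, throughout $10B$, a fixed measure of mass $c$ on these planes. The minimality of $\pi_B$ gives $\int_{10B}E_{\pi_B}\leqslant C\int_{10B}(E_\xi+\e\mu)$. By \eqref{eq:pack}, the oscillation of $\chi^2/w$ on the balls $10B$ costs $o(\cA)$. Therefore
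\[
\int\chi^2\lambda\leqslant C\int\chi^2E_\xi+C\e+o(\cA).
\]
Adding \eqref{eq:outer} and \eqref{eq:almost}, we get $\int w(\mu-\nu)\geqslant(c-C\eta_0)\cA-C'\e$. Choose $\eta_0$ small.
\end{proof}

\section{Energy bounds and compactness}\label{sec:6}

\subsection{The Higgs energy outside the calibrated support}

\begin{lemma}[Quantized flux]\label{lem:flux}
For compact $K\subset M\setminus\cS$, one has $\int_K|\hZ|=o(\cA)$ and $\int_K(\nu+\e V^2)\leqslant o(\cA)+C_K\e$. Moreover, $\nu(\{\rho\geqslant R\})\leqslant o(\cA)+C\e$.
\end{lemma}

\begin{proof}
A fixed small ball with closure disjoint from $\cS$ is eventually light for every $\eta$, by (F2). So the first two bounds follow from Lemmas~\ref{lem:clear} and~\ref{lem:pot}(b).

Let $\phi$ be a cutoff equal to $1$ near $\cS$ and supported in $\{\rho<R\}$. Let $\mathcal U\Subset M\setminus\cS$ be a smooth domain containing $\spt d\phi$. The Poincar\'e dual of $[d\phi\wedge\psi]\in H^5_c(\mathcal U)$ lies in the kernel of $H_2(\mathcal U;\mathbb R)\to H_2(M;\mathbb R)$. This kernel is spanned by finitely many maps of closed oriented surfaces $\Sigma_j$ into $\mathcal U$.

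Move each $\Sigma_j$ by the flows of finitely many vector fields which span $TM$ along it. This gives a family $\Sigma_{j,\tau}$, with $\tau$ in a small Euclidean ball. Let $p_j(\tau)=\int_{\Sigma_{j,\tau}}\ho$, and let $\bar p_j$ be its average against a fixed bump function. Then $\bar p_j=\int\ho\wedge\theta_j$ for a smooth closed form $\theta_j$ with compact support in $\mathcal U$. This form has a compactly supported primitive in $M$. Since $2d\ho=\hZ$ is bounded in $L^1_{\mathrm{loc}}$, the numbers $\bar p_j$ are bounded.

We have $\|dp_j\|_{L^1}\leqslant C\int_{\mathcal U}|\hZ|=o(\cA)$. By Lemma~\ref{lem:N}(b), the surface $\Sigma_{j,\tau}$ misses $\cN$ for all $\tau$ outside a set of measure $o(1)$. For these $\tau$, \eqref{eq:Chern} shows that the distance from $p_j(\tau)$ to $2\pi\mathbb Z$ has average $O(\e)$. By the Poincar\'e inequality, $\bar p_j$ is within $o(\cA)+C\e$ of $2\pi\mathbb Z$.

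Write $d\phi\wedge\psi=\sum t_j\theta_j+d\theta'$, with $\theta'$ compactly supported in $\mathcal U$. Then
\[
\int\phi\hn=-2\int\ho\wedge d\phi\wedge\psi=-2\sum t_j\bar p_j+o(\cA).
\]
Also $|\int\phi(\hn-\nu)|=|\int U\Delta\phi|\leqslant o(\cA)+C\e$, with $U$ as in Lemma~\ref{lem:tail}. So $\int\phi\nu$ lies within $o(\cA)+C\e$ of a fixed finite set. By (F2) it converges to the constant $\nu(M)$, which must therefore be the nearest point of that set for large $i$. Hence $\int(1-\phi)\nu\leqslant o(\cA)+C\e$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By (F3) and Lemma~\ref{lem:flux}, $(\mu-\nu)(\{\rho\leqslant s\})\leqslant o(\cA)+C\e s^3$ for all $s\geqslant R$. Integrating against $-w'(s)\,ds$ gives $\int w(\mu-\nu)\leqslant o(\cA)+C\e$. By Theorem~\ref{thm:coercive},
\[
\cA\leqslant C\e.
\]
Part (ii) follows from $\e(|F|-|a|)^2\leqslant\lambda$. Part (i) follows from $\mu\leqslant C(\nu+\lambda)$ and Lemma~\ref{lem:flux}.

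For (iii) we return to $X$. Lemmas~\ref{lem:pot}(b), \ref{lem:clear} and~\ref{lem:flux} now show that $\int_{\rho\geqslant R}(w|F|^2+|a|^2)\leqslant C$. Theorem~\ref{thm:coercive} gives $\int w(|F|^2-|a|^2)\geqslant-C$. Hence $y(R)\geqslant-C$, and (F3) yields
\begin{equation}\label{eq:sharp}
\int_{R\leqslant\rho\leqslant s}|F_i|^2\leqslant C+e^{Cs^{\nu_0}}\mathsf c_is^{n-4},\qquad\mathsf c_i=\lim_{s\to\infty}s^{4-n}\int_{\rho\leqslant s}|F_i|^2.
\end{equation}
The limit exists by (F3).

Let $\omega_\beta$ be the harmonic representative of $4\pi\beta$ on $\Sigma$, and put $\mathsf c=\|\omega_\beta\|_{L^2}^2/(n-4)$. We claim that $\mathsf c_i=\mathsf c$. For fixed $i$, the form $F^\perp$ decays exponentially and $|a|=O(\rho^{1-n})$, by \cite{FNO} and \cite[Theorem 2.16]{FO}. So the blow-downs of $\ho$ subconverge smoothly to a closed and coclosed form on the cone, of class $4\pi\beta$ and size $O(\rho^{-2})$. Its energy on $\{\rho\leqslant s\}$ is exactly $\mathsf c_is^{n-4}$. By the stress-energy identity, its radial component vanishes. It is therefore the pullback of $\omega_\beta$, which proves the claim.

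Now take any $i_j\to\infty$ and $s_j\to\infty$, and rescale the $i_j$th monopole by $1/s_j$. For $s\geqslant R$,
\[
s^{3-n}\int_{s\leqslant\rho\leqslant2s}|d\ho|\leqslant C\e s^{3-n}\|a\|_{L^2(\rho\geqslant R)}\|F\|_{L^2(R\leqslant\rho\leqslant2s)}\leqslant C\e s^{1-n/2}.
\]
This is summable over dyadic $s$. By Stokes' theorem, every weak $L^2_{\mathrm{loc}}$ limit $\omega'$ of the rescaled forms $\ho$ is closed and has class $4\pi\beta$. Harmonic forms minimize the $L^2$ norm in their class. Hence $\int_{\rho\leqslant s}|\omega'|^2\geqslant\mathsf cs^{n-4}$, with equality only if $\omega'=\omega_\beta$ there.

Since $|\ho|\leqslant|F|$, \eqref{eq:sharp} forces equality. It also forces the rescaled measures $|F|^2\vol$ to converge to $|\omega_\beta|^2\vol$ away from the vertex. As $|a|\leqslant C|F|$, the small energy estimate in (F4) bounds the rescaled curvatures near $\{\rho=1\}$. The sequences $i_j$ and $s_j$ were arbitrary, so (iii) follows.
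\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By \cite[Theorem 1.12]{Li1}, the forms $(4\pi m_i)^{-1}\ip{\Phi_i,F_i}+\sigma_i$ converge in $L^1_{\mathrm{loc}}$ to a form $\widetilde F_\infty$, which is smooth and closed on $X\setminus\cS$. By Theorem~\ref{thm:A}(i), the $\sigma_i$ are bounded in $L^1$ on a ball in $X\setminus\cS$. The space of $L^2$-harmonic $2$-forms is finite-dimensional, and by unique continuation the $L^1$ norm on a ball is a norm on it. So the $\sigma_i$ are bounded in $L^2(X)$.

By Theorem~\ref{thm:A}(iii), the potential defining $C_{\Lambda_0,i}$ is $O(1/m_i)$ outside a fixed compact set. This confines the loci to that set.

Pass to a subsequence with $\sigma_i\to\sigma_\infty$. Put $\omega_\infty=4\pi(\widetilde F_\infty-\sigma_\infty)$, and let $v_T$ be the Green potential of $4\pi\|T\|$. The connections $\nabla_i+\Phi_i\,d\theta'$ on $M\times S^1$ are $\mathrm{Spin}(7)$-instantons with energy density $e_i$. Their energy is locally bounded over $X\setminus\cS$.

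We apply Tian's theorem \cite[Theorem 4.2.3]{Tian}. It is stated for closed manifolds, but closedness only supplies the energy bound, and the proof is local. It gives a subsequence which converges smoothly modulo gauge outside a closed set of locally finite codimension-four measure. It also gives an integer rectifiable Cayley current $W'$ such that the limits of the energy densities and of the Chern--Weil forms exceed those of the limit connection by $16\pi^2\|W'\|$ and by a fixed multiple of $W'$, respectively. Everything is invariant under the circle actions. So $W'$ is the product of the circle factors with an associative or holomorphic current $W$ in $X\setminus\cS$.

Let $\mathcal W\subset X\setminus\cS$ be the set where the limit of $e_i\vol$ has positive $(n-4)$-density. This set is unchanged by passing to further subsequences. By \cite[Theorem 2]{FO}, $\cC\setminus\cS\subset\mathcal W$. Since the $\sigma_i$ converge, \cite[Theorem 4 and Corollaries 5 and 6]{FO} give (iv). In particular $e_i\to|\omega_\infty|^2+|dv_T|^2$ locally uniformly on $\Rab$, and so $\mathcal W=\cC\setminus\cS$. This set has measure zero. The equation $\omega_\infty\wedge\Theta=-*dv_T$ therefore extends to $X\setminus\cS$, and (ii) holds.

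The Chern--Weil form of the limit connection is smooth and closed over all of $X\setminus\cS$. Hence $W$ has no boundary there. A calibrated integral cycle has density at least one on its support, so $\mathcal W=\spt W$. This set is bounded because the loci $C_{\Lambda_0,i}$ are.

Finally, $W'$ is tangent to the last circle factor. So the component $\ip{\nabla_i\Phi_i\wedge F_i}$ of the Chern--Weil form has no singular part in the limit, and neither has $|\nabla_i\Phi_i|^2\vol$. Since $e_i\leqslant3|\nabla_i\Phi_i|^2+2(|F_i|-|\nabla_i\Phi_i|)^2$, Theorem~\ref{thm:A}(ii) bounds the mass of $W$. This proves (i). Together with $\cC=\cS\cup\mathcal O$, it also completes (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Theorem~\ref{thm:B}(iii), $\mathcal O\setminus\cS=\spt W$. If $W=0$, then $\Rab=X\setminus\cS$, and \cite[Theorem 2]{FO} gives Hausdorff convergence of the zero sets on compact neighbourhoods of $\cS$. The zero sets stay in a fixed compact set by Theorem~\ref{thm:B}, so the convergence is global.
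\end{proof}

\section{The resulting picture and open problems}\label{sec:7}

The limit of a large mass sequence has three parts. The calibrated cycle $T$, of codimension three, carries energy of order $m$. The abelian monopole is smooth away from $T$. The calibrated current $W$, of codimension four, has its boundary in $\spt T$ and carries energy of order one. The alternative with unbounded harmonic corrections in \cite[Corollary 6]{FO} never occurs, so the question in \cite[Section 8]{FO} about the nodal set of their normalized limit does not arise.

We do not decide whether $W\neq0$ can occur. Theorem~\ref{thm:B} reduces the problem of whether $\cC=\cS$ to this question about instanton bubbling along associatives or holomorphic curves, possibly with boundary on $T$. Our estimates near $\cS$ are integral estimates, and they do not show that effective codimension-three monotonicity holds at points of $\cS$. Extending the Fueter analysis of \cite{Li2} to singular cycles also remains open.

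\end{document}
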